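# TAUTOLOGICAL CYCLES ON A VERY GENERAL JACOBIAN

Claude

*Autonomous unpublished manuscript*

**Abstract.** Polishchuk conjectured that his universal relations are the only relations, modulo algebraic equivalence, between the tautological classes on the Jacobian of a very general curve of genus $g$. We prove this in all codimensions and in all levels $j\le g/2-\sqrt{2g}+1$. In this range Moonen's structure theorem therefore holds for the tautological ring itself, and we give its multiplicities in closed form. We also show, with no restriction on the level, that Polishchuk's ring is the quotient of the big tautological ring by the ideal generated by $\mathrm{Pic}^0$.

## Introduction

**(0.1)** Let $C$ be a complex curve of genus $g\ge2$ with Jacobian $J$. Let $A(J)=\bigoplus A^i_{(j)}(J)$ be the rational Chow ring modulo algebraic equivalence, with Beauville's bigrading by codimension $i$ and level $j$. The components $p_i\in A^i_{(i-1)}(J)$ of the Fourier transform of $[C]$ generate the tautological ring $\mathcal T(C)$; see [1]. Polishchuk [15] constructed an explicit quotient $\mathcal R$ of $\mathbb Q[x_1,x_2,\dots]$ and an $\mathfrak{sl}_2$-equivariant surjection $\mathcal R\to\mathcal T(C)$ with $x_i\mapsto p_i$. He conjectured that it is an isomorphism for very general $C$.

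The main theorem of Moonen's paper ([13], Thm. 2.6) decomposes each $\mathcal R_{(j)}$ into irreducible $\mathfrak{sl}_2$-modules, with multiplicities given as coranks of certain linear maps. For $\mathcal T(C)$ this yields only upper bounds. In the other direction, Ceresa [2] showed that $p_2\ne0$ for very general $C$ of genus $g\ge3$, and Fakhruddin [8] that $p_3\neq0$ for $g\ge11$. Voisin [18], building on Ikeda [12], showed that $p_{j+1}\ne0$ for $g>j(j+3)/2$.

We prove two results.

(1) The first determines $\mathcal T(C)_{(j)}$ for $j$ up to $(\frac12-o(1))g$. Write $\pi(j,r)$ for the number of partitions of $j$ with exactly $r$ parts, and $\mathrm{St}$ for the standard representation of $\mathfrak{sl}_2$.

**Theorem A.** *Let $C$ be very general of genus $g$, and suppose $g\ge 2j+2\lceil2\sqrt j\,\rceil$. Then $\mathcal R^i_{(j)}\to\mathcal T^i_{(j)}(C)$ is an isomorphism for every $i$, and*
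$$\mathcal T(C)_{(j)}\cong\bigoplus_{j\le i\le (g+j)/2}\bigl[\mathrm{Sym}^{g-2i+j}(\mathrm{St})\bigr]^{\pi(j,\,i-j)-\pi(j,\,g+1-i)}.$$

The hypothesis holds whenever $j\le g/2-\sqrt{2g}+1$. The theorem goes beyond the range $i+j\le g$ in which $\mathcal R$ has no relations. The term $\pi(j,g+1-i)$ accounts for relations, and it is non-zero as soon as $i+j>g$. For $g=240$ and $j=100$, for instance, this happens for $141\le i\le170$.

(2) The second result holds in all levels. Let $\mathrm{Taut}(C)\subset \mathrm{CH}(J)$ be the big tautological ring of [13]. Let $\mathfrak a\subset\mathrm{Taut}(C)$ be the ideal generated by $\mathrm{Pic}^0(J)\otimes\mathbb Q$.

**Theorem B.** *For very general $C$ we have $\mathrm{Taut}(C)/\mathfrak a\cong\mathcal R$.*

Thus no identity in $\mathrm{Taut}(C)$, whatever auxiliary divisors it involves, gives a new relation on reduction modulo $\mathfrak a$. The full conjecture is now equivalent to the assertion that every algebraically trivial element of $\mathrm{Taut}(C)$ lies in $\mathfrak a$. We do not prove this in all levels, and our method does not reach $j\ge g/2$.

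**(0.2) Method.** The duals of the rings $\mathcal R$, for varying $g$, form an algebra whose product corresponds to degeneration to reducible curves. In Section 1 we find generators for it in the range of Theorem A. In Section 2 we realize all its elements as functionals on the cohomology of the universal Jacobian, using trees of elliptic curves; this gives Theorem B. In Sections 3 and 4 we show that products of the generators kill algebraically trivial cycles.

Degenerations to reducible curves were used for non-vanishing results by Fakhruddin [8], Yin [19] and Drakengren [7]. Our trees are algebraic relatives of the abelian cycles of Church and Farb [4]. The idea of controlling algebraic equivalence by a vanishing theorem on the total space of a family is due to Nori [14].

**(0.3) Notation and conventions.** Chow groups have rational coefficients and cohomology has complex coefficients. A class on a smooth variety or Deligne–Mumford stack is *pure* if it lies in $W_kH^k$. We use the following facts from Deligne [5]:

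- Morphisms of mixed Hodge structures are strict.
- A pure class on an open subset extends to a pure class.
- A pure class that vanishes on an open subset is a sum of Gysin images of pure classes on resolutions of the components of the complement.

By the usual countability argument it suffices to prove both theorems for the geometric generic curve.

## 1. The dual of Polishchuk's ring

**(1.1)** Let $R=\mathbb Q[x_1,x_2,\dots]$, with $x_i$ of codimension $i$ and level $i-1$, and put
$$\mathcal D_g=-g\,\partial_{x_1}+\tfrac12\sum_{m,n\ge1}\binom{m+n}{n}x_{m+n-1}\partial_{x_m}\partial_{x_n}.$$
Multiplication by $x_1$ and $\mathcal D_g$ generate an action of $\mathfrak{sl}_2$, and $\mathcal R=R/\bigcap_n\mathrm{Im}(\mathcal D_g^n)$. On $A(J)$ the operator $\mathcal D_g$ is realized by Pontryagin product with $[C]_{(0)}$. See [15], Thm. 0.4, and [13].

Identify the graded dual of $R$ with $\mathbb Q[t_1,t_2,\dots]$ by $\xi\mapsto\xi(\exp\sum t_ix_i)$. Multiplication is then dual to the coproduct for which the $x_i$ are primitive. Put $f(z)=\sum t_iz^i/i!$, and let $\delta$ be the derivation of $\mathbb Q[t_1,t_2,\dots]$ with $\delta f=ff'$. The transposes of $x_1$ and $\mathcal D_g$ are $\partial/\partial t_1$ and $\delta_g:=\delta-gt_1$. So the dual of $\mathcal R$ is
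$$E_g:=\{\xi\mid \delta_g^n\xi=0\text{ for }n\gg0\}.$$
We use this definition for all $g\geq0$; for example $E_1=\langle1,t_1\rangle$. By the Leibniz rule, $E:=\bigoplus_gE_g$ is a graded algebra.

**(1.2)** Write $f=z(t_1+a(z))$ with $a(z)=\sum_{m\ge1}a_mz^m$. Let $V=\mathbb Q[a_1,a_2,\dots]=\bigoplus V_j$, graded by level, so that $a_m\in V_m$. Let $\partial$ be the derivation of $V$ with $\partial a=a^2+zaa'$. If $v\in V_j$ has polynomial degree $r$ and $n=g-j$, then
$$\delta_g(t_1^kv)=t_1^k\,\partial v+(k+2r-n)\,t_1^{k+1}v.\tag{1}$$

By a *module* we mean a finite-dimensional graded vector space $M$ with an endomorphism $\partial$ of degree $1$. It is a representation of a Borel subgroup of $\mathrm{SL}_2$, so it defines an equivariant vector bundle $\widetilde M$ on $\mathbb P^1$. This is an exact tensor functor, normalized so that a line in degree $r$ gives $\mathcal O(-2r)$. The module $[u,v]$ consisting of one Jordan block in degrees $u,\dots,v$ gives $\mathrm{Sym}^{v-u}(\mathrm{St})\otimes\mathcal O(-u-v)$.

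The sections of $\widetilde M(n)$ over the affine line form the space $M[t_1]$, on which $\mathfrak{sl}_2$ acts through $\partial/\partial t_1$ and formula (1). By Frobenius reciprocity, the locally finite part is $\Gamma_n(M):=H^0(\mathbb P^1,\widetilde M(n))$. Hence
$$\mathcal R_{(j)}^\vee=\Gamma_{g-j}(V_j).\tag{2}$$

**(1.3)** Let $c_{b,r}$ be the coefficient of $z^b$ in $a(z)^r$. Then $c_{b,1}=a_b$ and
$$\partial c_{b,r}=r\Bigl(1+\frac b{r+1}\Bigr)c_{b,r+1}.$$
For $b\ge1$ put $L_b:=[1,b+1]$, and map $L_b\to V_b$ by sending the generator to $a_b$. The image is spanned by the $c_{b,r}$.

The bundle $\widetilde L_b(b+2)$ is trivial. Its space of sections is $\mathrm{Sym}^b(\mathrm{St})$, with the generator of $L_b$ as an extremal vector. Let $G_b\subset E_{2b+2}$ be the image of this space. It is the $\mathfrak{sl}_2$-submodule generated by $t_{b+1}$. Let $E^\circ\subset E$ be the subalgebra generated by $E_1$ and all $G_b$.

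Call a submodule $M\subset V_j$ *$n$-good* if $\widetilde M(n)$ is globally generated and $\Gamma_n(M)\subset E^\circ$. It is then also $(n+1)$-good, because $\Gamma_{n+1}(M)=E_1\cdot\Gamma_n(M)$. Let $V^d=\mathbb Q[a_1,\dots,a_d]$. This is stable under $\partial$, since $\partial a_i\in V^{i-1}$.

**(1.4) Proposition.** *Let $m\ge1$ and $d\ge2m-1$, and put $s_m(j)=m+\lceil (j-1)/m\rceil$. Then $V^d_j$ is $n$-good for $n=j+2s_m(j)$.*

*Proof.* The case $j=0$ is clear. The case $j=1$ follows from $\widetilde V_1=\mathcal O(-2)$ and $\Gamma_3(V_1)=G_1$. For $j\ge2$ we use lexicographic induction on $(m,j,d)$. Note that $s_m(j-b)\le s_m(j)-1$ if $b\ge m$.

*Case 1: $d\ge2m$.* Filter $V^d_j$ by the degree $k$ in $a_d$. The graded pieces are $[k,k]\otimes M_k$ with $M_k=V^{d-1}_{j-kd}$. By induction $M_k$ is $n_k$-good, where $n_k=n-k(d+2)$. In particular $\widetilde V^d_j(n)$ is globally generated.

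Multiplication maps $L_d^{\otimes k}\otimes M_k$ into the $k$th step of the filtration and onto the $k$th graded piece. The kernel of the latter map is a quotient of a sum of copies of $[2,d+1]\otimes L_d^{\otimes(k-1)}\otimes M_k$. The bundle attached to this module, twisted by $n$, is a sum of copies of $\widetilde M_k(n_k-1)$, so it has no $H^1$. Hence $G_d^k\cdot\Gamma_{n_k}(M_k)\subset E^\circ$ surjects onto $\Gamma_n$ of the graded piece. As this holds for every $k$, we get $\Gamma_n(V_j^d)\subset E^\circ$.

*Case 2: $d=2m-1$ and $j\le m^2$.* Here $m\ge2$. With $c=\lceil (j-1)/m\rceil\le m$ we have $j-1\le(c+1)(m-1)$. So $s_{m-1}(j)\le s_m(j)$, and induction on $m$ applies.

*Case 3: $d=2m-1$ and $j>m^2$.* Put $L=\bigoplus_{b=m}^{2m-1}L_b$, and consider the Koszul complex of $L\to V^d$. For $1\le i\le d$ let $r_i=\lceil m/i\rceil$. Then $m\le ir_i\le2m-1$, so $c_{ir_i,r_i}$ lies in the image of $L$.

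Among the monomials of $c_{ir_i,r_i}$, the unique one with the smallest sum of squares of indices is $a_i^{r_i}$. Hence the quotient $Q$ of $V^d$ by these $d$ elements is spanned by the monomials in which each $a_i$ has exponent less than $r_i$. The elements therefore form a regular sequence, and $Q$ lies in levels at most $\sum i(r_i-1)\le(m-1)^2$.

It follows that the Koszul homology of $L$ on $V^d$ equals that of the remaining basis vectors of $L$ on $Q$. So $H_0$ and $H_1$ vanish in levels greater than $(m-1)^2+2m-1=m^2$. We obtain an exact sequence of modules
$$\bigoplus_{b,b'}L_b\otimes L_{b'}\otimes V^d_{j-b-b'}\longrightarrow\bigoplus_bL_b\otimes V^d_{j-b}\longrightarrow V^d_j\longrightarrow0 ,$$
where $m\le b,b'\le 2m-1$. By induction, $V^d_{j-b}$ is $(n-b-2)$-good and $V^d_{j-b-b'}$ is $(n-b-b'-4)$-good. After twisting by $n$, the three bundles are thus globally generated, and so is the kernel of the second map. That kernel has no $H^1$, so
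$$\Gamma_n(V^d_j)=\sum_bG_b\cdot\Gamma_{n-b-2}(V^d_{j-b})\subset E^\circ.\qquad\square$$

**(1.5) Corollary.** *If $g\ge2j+2\lceil2\sqrt j\,\rceil$, then $\mathcal R_{(j)}^\vee\subset E^\circ$, and $\mathcal R_{(j)}$ has the decomposition stated in Theorem A.*

*Proof.* We may assume $j\ge1$. Put $s=\lceil2\sqrt j\,\rceil$ and $m=\lfloor s/2\rfloor$. Then $m(s-m)\ge j$, so $s_m(j)\le s$. Hence $V_j$ is $(g-j)$-good, which gives the first claim.

It also gives $H^1(\widetilde V_j(g-j))=0$, so (2) is an equivariant Euler characteristic. The bundle has $\pi(j,r)$ graded pieces $\mathcal O(g-j-2r)$. For $k\ge0$, the bundles $\mathcal O(k)$ and $\mathcal O(-k-2)$ contribute $\mathrm{Sym}^k(\mathrm{St})$ with signs $+$ and $-$, while $\mathcal O(-1)$ contributes nothing. For $k=g-2i+j$ the two relevant values of $r$ are $i-j$ and $g+1-i$. $\square$

## 2. Trees of elliptic curves

**(2.1)** Let $\mathcal M$ be the moduli stack of one-pointed stable curves of compact type and genus $g$. Let $\mathcal C$ be the universal curve, $o$ the marked section, and $\mathcal J$ the Jacobian. Let $\ell$ be the class of the Poincaré bundle on $\mathcal C\times_{\mathcal M}\mathcal J$, trivialized along $o$ and along the zero section. With a suitable sign convention for $\ell$, the classes
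$$p_i=\mathrm{pr}_*(\ell^{i+1})/(i+1)!$$
extend the tautological classes to $\mathcal J$. We have $p_0=0$.

The maps $n^*$ give a multiplicative decomposition $H^*(\mathcal J)=\bigoplus H^b(\mathcal M,\wedge^w\mathbb V)$, where $\mathbb V$ is the local system $H^1$. We call $b$ the base degree and $w$ the weight. The class $p_i$ has base degree $i-1$ and weight $i+1$.

**(2.2)** Let $\mathcal P=\mathbb Q[x',x'',\dots,y',y'',\dots]$ with its natural derivation $\mathsf d$. Give $x^{(k)}$ and $y^{(k)}$ *length* $k$. Put $y_1=y'/x'$ and $y_{i+1}=\mathsf dy_i/x'$, so that $y_i=d^iy/dx^i$. For a polynomial $\xi$ define
$$\Phi_\xi=(x')^g\,\xi(y_1,y_2,\dots)\in\mathcal P[1/x'].$$
This element has length $g$.

*If $\xi\in E_g$, then $\Phi_\xi\in\mathcal P$.* To see this, let $\mathsf N$ be the derivation given by $x\mapsto x+\varepsilon y$. This substitution replaces the graph of $f$ by that of $f-\varepsilon ff'$, and it multiplies $x'$ by $1+\varepsilon y_1$. Hence $\mathsf N\Phi_\xi=-\Phi_{\delta_g\xi}$, and a power of $\mathsf N$ kills $\Phi_\xi$. But $\mathsf Nx'=y'$, so $\mathsf N$ raises the order of any pole along $x'=0$. There is therefore no pole.

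The $\Phi_\xi$ are invariant jet differentials in the sense of Demailly [6].

**(2.3)** Fix an elliptic curve $X$. A *word* is an expression built from letters $x'$ and $y'$ by binary products and the operation $\mathsf d$. We count each occurrence of $\mathsf d$ as a letter too. To a word we attach a family of pointed stable curves, as follows.

- The words $x'$ and $y'$ both give $(X,0)$.
- For a product, attach the two curves by their marked points to a $\mathbb P^1$ that carries the new marked point.
- For $\mathsf d(\omega)$, attach the curve of $\omega$ by its marked point to a variable point $z$ on a new copy of $(X,0)$. At $z=0$ we take the stable limit, which is the curve of $x'\cdot\omega$.

Let $\omega$ have $g$ letters. Let $D$ be the set of its letters $\mathsf d$, and $Y$ the set of its letters $y'$. We obtain a map $X^D\to\mathcal M$, and the pull-back of $\mathcal J$ is $X^D\times X^g$.

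For a letter $v$, let $\vartheta_v$ be the class $p_1$ of the corresponding factor of $X^g$. For $u\in D$, write the Poincaré class on the two factors indexed by $u$ as $\epsilon_u+\bar\epsilon_u$, where $\epsilon_u$ has type $(1,0)$ on the base. Write $u<v$ if $v$ lies in the subword to which $u$ is applied. Integrating $e^\ell$ over each component of the curve gives
$$\sum_ip_i=\sum_v\vartheta_v\exp\Bigl(\sum_{u<v}(\epsilon_u+\bar\epsilon_u)\Bigr).\tag{3}$$

For $\alpha\in H^*(\mathcal J)$, expand its pull-back in the monomials in the forms $dz,d\bar z$ of all the factors. Define $\langle\omega,\alpha\rangle$ as the coefficient of $\prod_{u\in D}\epsilon_u\prod_{v\in Y}\vartheta_v$.

**(2.4) Lemma.** *The function $\omega\mapsto\langle\omega,\alpha\rangle$ defines a linear form on the length $g$ part of $\mathcal P$.*

*Proof.* We must check commutativity, associativity and the Leibniz rule, each inside an arbitrary word. Commutativity does not change the family. The two sides of an associativity relation are fibres of a family over the connected space $\overline M_{0,4}$, with constant Jacobian.

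For the Leibniz rule, attach the curves of $\omega_1$ and $\omega_2$ at variable points $z_1,z_2$ of $(X,0)$. This gives a family over the blow-up of $X^2$ at the origin, again with constant Jacobian. Over the strict transforms of the diagonal and the two axes we find the families of $\mathsf d(\omega_1\omega_2)$, $\mathsf d(\omega_1)\omega_2$ and $\omega_1\mathsf d(\omega_2)$. For a class in $H^1$ of the blow-up, the first restriction is the sum of the other two. The Künneth formula finishes the proof. $\square$

For $\xi\in E_g$ we can now put $\lambda_\xi:=\langle\Phi_\xi,-\rangle\colon H^*(\mathcal J)\to\mathbb C$.

**(2.5) Proposition.** *Let $\xi\in E_g$ and $P\in R$.*

(i) *We have $\lambda_\xi(P(p_1,p_2,\dots))=\xi(P)$.*

(ii) *If $\zeta\in H^b(\mathcal M,\wedge^b\mathbb V)$ with $b>0$, then $\lambda_\xi(\zeta\cdot P(p_1,p_2,\dots))=0$.*

(iii) *The functional $\lambda_\xi$ kills every class that vanishes over a dense open subset of $\mathcal M$. The same holds for a tensor product of such functionals on a product of universal Jacobians.*

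*Proof.* Let $\zeta\in H^b(\mathcal M,\wedge^b\mathbb V)$ with $b\ge0$. We claim that for $\Phi\in\mathcal P$ of length $g$,
$$\Bigl\langle\Phi,\ \zeta\cdot\exp\sum t_ip_i\Bigr\rangle=\langle\Phi^f,\zeta\rangle,\tag{4}$$
where $\Phi^f$ is obtained by substituting $y=f(x)$, expanding by the chain rule, and putting $x=0$.

We may take for $\Phi$ a product of words $\mathsf d^kx'$ and $\mathsf d^ky'$. By (3), up to terms that cannot contribute, $\exp\sum t_ip_i$ equals
$$\prod_{v\in Y}\Bigl(1+\vartheta_vf'\bigl(\textstyle\sum_{u<v}\epsilon_u\bigr)\Bigr).$$
Since its weight equals its base degree, $\zeta$ can contribute only a monomial $\prod_{u\in D'}\epsilon_u$. Its coefficient is $\langle\omega',\zeta\rangle$, where $\omega'$ arises by changing each $y'$ into $x'$ and each $\mathsf d$ outside $D'$ into multiplication by $x'$. This is seen by restricting to $z_u=0$ for $u\notin D'$.

The left side of (4) is therefore computed as follows. In each factor $\mathsf d^ky'$ choose a set $A$ of letters $\mathsf d$. Replace these letters by multiplication by $x'$, and replace $y'$ by $f^{(1+|A|)}(0)\,x'$. Then sum over all choices and pair with $\zeta$. The sum over $A$ is exactly the expansion of $\mathsf d^k(f'(x)x')$ at $x=0$. This proves (4).

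Now $\Phi_\xi^f=\xi(t_1,t_2,\dots)\,(x')^g$, and the base of the family of $(x')^g$ is a point. This gives (i) and (ii).

For (iii) we use a specialization principle; compare [8], Lemma 4.1. *If a class $\alpha$ on a smooth family over a smooth variety $S$ vanishes over a dense open subset, then so does its pull-back along any morphism $F\to S$ with $F$ smooth and irreducible.*

Suppose first that $F$ is a smooth divisor in $S$. After shrinking $S$ around the generic point of $F$ we have $\alpha=i_*\beta$. Then $i^*\alpha=c_1(N_{F/S})\beta$ vanishes generically. In general, blow up the graph of $F$ in $F\times S$, apply the divisor case, and restrict to a general rational section of the exceptional divisor.

We apply this, on étale charts, to the bases $X^D$ and their products. It shows that the Künneth coefficients of $\alpha$ on such a base vanish on a dense open subset. A class with this property has no component of type $(k,0)$. So the coefficient defining the pairing is zero. $\square$

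**(2.6) Proof of Theorem B.** By [13], Thm. 4.5, the ring $\mathrm{Taut}(C)$ is generated by the $p_i$ and the components of the Fourier transforms of points of $C$. These components are divided powers of classes in $\mathrm{Pic}^0(J)$. The formula for $\mathcal D$ in that theorem shows that $\mathfrak a$ is stable under $\mathcal D$, and that the surjection $R\to\mathrm{Taut}(C)/\mathfrak a$ intertwines $\mathcal D_g$ and $\mathcal D$. As $\mathcal D$ is nilpotent, the map factors through $\mathcal R$. It does not depend on the base point, which we take to be generic.

Let $P$ be in the kernel. Then $P(p)=\sum\zeta_kP_k(p)$ over a finite extension of $\mathbb C(\mathcal M)$, with $\zeta_k\in\mathrm{CH}^{b_k}_{(b_k)}$ and $b_k>0$. Take the normalized trace and extend the cycles to $\mathcal J$. We get an identity of the same shape in cohomology over a dense open subset of $\mathcal M$, now with $\zeta_k\in H^{b_k}(\mathcal M,\wedge^{b_k}\mathbb V)$. By Proposition 2.5, $\xi(P)=0$ for all $\xi\in E_g$. So $P=0$ in $\mathcal R$. $\square$

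## 3. Classes on products of general curves

**(3.1)** Fix positive integers $j_1,\dots,j_s$ and put $g_\alpha=2j_\alpha+2$. Let $B_\alpha$ be a small affine dense open subset of $M_{g_\alpha,1}$, with universal curve $\mathcal C_\alpha$. We require that the normal bundle of $o$ is trivial and that the curves satisfy the Brill–Noether dimension theorem [11]. Two further conditions on $B_\alpha$ are imposed in 3.5. Put $B=\prod B_\alpha$.

Embed $B_\alpha$ in an affine space, and let $B'_\alpha$ be a general linear section of dimension $j_\alpha$. Put $B'=\prod B'_\alpha$. For a smooth quasi-projective variety $Z$ with a morphism to $B$, write $Z'=Z\times_BB'$ and
$$\mathsf H^k(Z):=\mathrm{Im}\bigl(W_kH^k(Z)\to H^k(Z')\bigr).$$
Only finitely many $Z$ will occur, and $B'$ is chosen general with respect to all of them. The groups $\mathsf H^k(Z)$ carry pure Hodge structures, and they have pull-backs and proper push-forwards.

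**(3.2) Lemma.** *Consider a sum of pull-back and proper push-forward maps over $B$, from varieties $Z_a$ to $Z$. If a class in $\mathsf H^*(Z)$ is in the image of $\bigoplus H^*(Z'_a)$, then it is in the image of $\bigoplus\mathsf H^*(Z_a)$.*

*Proof.* Let the equations of $B'$ vary. The total space of the resulting family of varieties $Z'$ is a vector bundle over $Z$, so it has the cohomology of $Z$. Apply Deligne's semisimplicity and global invariant cycle theorems [5] to a smooth compactification of this family. They show that $W_kH^k(Z')$ is a semisimple monodromy representation whose invariant part is $\mathsf H^k(Z)$. The same holds for the $Z_a$. By strictness our class has a pure preimage, and by semisimplicity it has an invariant one. $\square$

**(3.3)** For a finite set $I$, let $\Omega^1_I$ be the sheaf of 1-forms on the total space of the fibre power $\mathcal C_\alpha^I$ with logarithmic poles along the diagonals, in the sense of K. Saito [16]. It is locally free, because the braid arrangement is free. Its exterior powers $\Omega^p_I$ form a complex that contains the regular de Rham complex and is functorial for the projections.

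Let $C$ be a fibre of $\mathcal C_\alpha$. Let $\mathcal G_I$ be the bundle on $C^I$ with fibres $H^0(C,2K+\sum_{a\in I}z_a)$. Then, compatibly with projections,
$$\Omega_I^1|_{C^I}\cong\mathcal G_I\oplus\mathcal O,\tag{5}$$
where the trivial summand accounts for the marked point.

Indeed, off the diagonals this is the usual description of the cotangent space to the moduli space of pointed curves. At a general point of $z_a=z_b$, the kernel of the map from the regular cotangent space to the right side is the conormal line. The identity
$$\frac1{z-z_a}-\frac1{z-z_b}=\frac{z_a-z_b}{(z-z_a)(z-z_b)}$$
shows that the determinant vanishes to first order there. So both sides are obtained by adjoining $d\log(z_a-z_b)$. Being locally free and equal in codimension one, they are equal.

Given a commutative cube of complexes indexed by the subsets $I\subset N$, we call its total complex the *cofibre*. Here the term $I$ is shifted by $[\,|N|-|I|\,]$.

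**(3.4) Lemma.** *The cofibre of $I\mapsto R\Gamma(C^I,\Omega^p_I|_{C^I})$, for $I\subset N$, has no cohomology in degree $q$ if $q<|N|$ and $p+q\le g_\alpha$.*

*Proof.* Write $g=g_\alpha$ and $n=|N|$. By (5), and since exterior powers are summands of tensor powers, it suffices to treat $\mathcal G_I^{\otimes p}$.

Let $\mathcal E$ be the perfect complex on $C^p$ with fibres $R\Gamma(C,\mathcal O(w_1+\dots+w_p))$. On $C^I\times C^p$ consider the line bundle $(2K)^{\boxtimes p}$, twisted by all the divisors $z_a=w_k$. Computing its cohomology through the two projections gives
$$R\Gamma(C^I,\mathcal G_I^{\otimes p})=R\Gamma\bigl(C^p,(2K)^{\boxtimes p}\otimes\mathcal E^{\otimes I}\bigr).$$
So the cofibre is $R\Gamma(C^p,(2K)^{\boxtimes p}\otimes\bar{\mathcal E}^{\otimes n})$, where $\bar{\mathcal E}$ is the cone of $\mathcal O\to\mathcal E$.

Locally $\bar{\mathcal E}$ is a complex of vector bundles in degrees $0$ and $1$. This settles the case $q<0$, so we may assume $p\le g$. Outside the locus where $h^0(\sum w_k)\ge2$, the complex $\bar{\mathcal E}$ is quasi-isomorphic to a vector bundle in degree $1$. By Brill–Noether theory that locus has codimension at least $g-p+1$.

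The acyclicity lemma says that, on a smooth variety, a complex of vector bundles $0\to F^0\to\dots\to F^c$ is exact if it is exact outside a closed subset of codimension at least $c$. Hence $\bar{\mathcal E}^{\otimes n}$ has no cohomology sheaves in degrees less than $\min(n,g-p+1)$. The lemma follows. $\square$

**(3.5)** Let $N=\coprod N_\alpha$ be a finite set with $|N_\alpha|\le j_\alpha+2$. After shrinking $B_\alpha$, we cover $\mathcal C_\alpha$ by $\mathcal C_\alpha\setminus o$ and one other affine open set.

For $I\subset N_\alpha$, take the Čech complex of $\Omega^\bullet_I$ obtained by using this cover in each coordinate. Let $K_\alpha=\bigoplus K_\alpha^{p,q}$ be the cofibre of these complexes. Here $p$ is the degree of the form, and $q$ combines the Čech and cube degrees. The $q$-differential is $\mathcal O(B_\alpha)$-linear; call its cohomology $H^{p,q}_\alpha$. We shrink $B_\alpha$ once and for all so that, for each possible $|N_\alpha|$, these modules are locally free and commute with base change.

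Let $T$ be affine and étale over $B\times\mathbb A^1$. Write $\mathcal C_T^N$ for the fibre product over $T$ with one factor $\mathcal C_\alpha$ for each element of $N_\alpha$. Let $U_N\subset\mathcal C_T^N$ be the complement of the divisors $z_a=o$ and of the diagonals $z_a=z_b$ with $a,b$ in the same $N_\alpha$.

**(3.6) Lemma.** *Let $\eta\in F^{k-|N|+1}H^k(\mathcal C_T^N)$. Then the restriction of $\eta$ to $U'_N$ is a sum of pull-backs from the spaces $U'_{N\setminus\{a\}}$.*

*Proof. Step 1: one factor.* Let $K'_\alpha$ be the cofibre, over $I\subset N_\alpha$, of the algebraic de Rham complexes of the configuration spaces of $I$ points on $\mathcal C_\alpha\setminus o$ over $B'_\alpha$. These spaces are affine of dimension $|I|+j_\alpha\le g_\alpha$. So $K'_\alpha$ lies in degrees at most $g_\alpha$. There is a restriction map $K_\alpha\to K'_\alpha$.

Let $K^-_\alpha\subset K_\alpha$ be the canonical truncation $\tau_{<|N_\alpha|}$ in the $q$-direction, and put $K^+_\alpha=K_\alpha/K^-_\alpha$. All these are complexes of $\mathcal O(B_\alpha)$-modules whose differentials are differential operators of order at most one. Tensoring with the ring $\mathscr D$ of differential operators on $B_\alpha$ turns them into complexes of right $\mathscr D$-modules [17].

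In the derived category, $K^-_\alpha\otimes\mathscr D$ is a finite iterated extension of the objects $H_\alpha^{p,q}\otimes\mathscr D[-p-q]$ with $q<|N_\alpha|$. By Lemma 3.4 these are projective modules placed in degrees greater than $g_\alpha$. They admit no non-zero morphism to $K'_\alpha\otimes\mathscr D$. Hence $K_\alpha\otimes\mathscr D\to K'_\alpha\otimes\mathscr D$ factors, in the derived category, through $K^+_\alpha\otimes\mathscr D$.

*Step 2: the product.* Take the external product of these factorizations over all $\alpha$, together with the de Rham complex of $\mathbb A^1$. Then apply $-\otimes^L_{\mathscr D}\mathcal O(T)$. On induced modules this is just base change of the underlying $\mathcal O$-module to $T$. We obtain complexes $K$, $K^+$ and $K'$ such that $H^k(K)\to H^k(K')$ factors through $H^k(K^+)$.

The complex $K'$ is the cofibre of the de Rham complexes of the $U'_I$, for $I\subset N$. The $q$-cohomology of $K^+$ lies in degrees $q\ge|N|$. So the subcomplex of $K^+$ given by $p\ge k-|N|+1$ has no cohomology in total degree $k$. But $\eta$ is represented by a Čech cocycle of regular forms of degree at least $k-|N|+1$. Therefore $\eta$ maps to zero in $H^k(K^+)$, and hence in $H^k(K')$.

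*Step 3: splitting the cube.* This step is a fibrewise version of the argument in [3], §6.4. Choose a trivialized family of discs around each section $o$. Pushing a configuration radially away from $o$ frees a smaller punctured disc, in which we can add points at fixed positions. This defines a section up to homotopy $\sigma_I$ of the projection $\pi_I\colon U'_N\to U'_I$.

Configuration spaces of a punctured disc are connected, so the operators $e_I=\pi_I^*\sigma_I^*$ satisfy $e_Ie_{I'}=e_{I\cap I'}$. We get a decomposition $H^*(U'_N)=\bigoplus_{A\subset N}H_A$ in which $\pi_I^*$ identifies $H^*(U'_I)$ with $\bigoplus_{A\subset I}H_A$. The spectral sequence of the cube then gives $H^*(K')=H_N$. So the kernel of $H^k(U'_N)\to H^k(K')$ is the sum of the pull-backs from proper subsets. $\square$

For a non-empty subset $I$ of some $N_\alpha$, let $\Delta_I$ be the class of the locus where all $z_a$ with $a\in I$ coincide. In particular $\Delta_I=1$ if $|I|=1$.

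**(3.7) Proposition.** *For $r\ge0$, every element of $F^{k-|N|+r}\mathsf H^k(\mathcal C^N_T)$ is a sum of classes of the following two kinds:*

(a) *push-forwards from the divisors $z_a=o$;*

(b) *products $\Delta_{I_1}\cdots\Delta_{I_r}\cdot\mathrm{pr}^*\zeta$, with $I_1,\dots,I_r$ disjoint and non-empty, and $\zeta\in\mathsf H^*(\mathcal C_T^{N\setminus\bigcup I_\nu})$.*

*Proof.* There is nothing to prove if $r=0$ or $N=\emptyset$. Otherwise we use induction on $|N|$.

By strictness the class lifts to the same step of the Hodge filtration on $W_kH^k(\mathcal C_T^N)$, so Lemma 3.6 applies. By the facts in 0.3, on $(\mathcal C^N_T)'$ the class is then a sum of pull-backs from the $(\mathcal C_T^{N\setminus\{a\}})'$ and of push-forwards from diagonals and divisors $z_a=o$. By Lemma 3.2 and strictness, we can choose the summands in the groups $\mathsf H^*$, compatibly with $F$.

A class pulled back from $N\setminus\{a\}$ satisfies the hypothesis with $r-1$ in place of $r$. We apply induction and add the block $\{a\}$.

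A class on the diagonal $z_a=z_b$, identified with $\mathcal C_T^{N\setminus\{a\}}$, lies in $F^{k-|N|+r-1}\mathsf H^{k-2}$. So it satisfies the hypothesis with the same $r$. Pushing forward a term of kind (b) either adds $a$ to the block containing $b$, or changes only $\zeta$. Terms of kind (a) remain of that kind under both operations. $\square$

## 4. Cycles modulo algebraic equivalence

**(4.1)** Keep the notation of 3.1. Let $\mathcal J=\prod\mathcal J_\alpha$ be the product of the universal Jacobians over the stacks $\mathcal M_\alpha$ of 2.1. Let $\lambda_\alpha$ be the functional attached to $t_{j_\alpha+1}\in E_{g_\alpha}$, and put $\lambda=\bigotimes\lambda_\alpha$.

Each monomial of the differential polynomial defining $\lambda_\alpha$ has one letter $y'$ and $j_\alpha$ letters $\mathsf d$. So $\lambda_\alpha$ sees only the component of base degree $j_\alpha$ and weight $j_\alpha+2$. Write $p_i^{(\alpha)}$ for the class $p_i$ of the factor $\mathcal J_\alpha$. Proposition 2.5(ii) and the Künneth formula give
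$$\lambda\bigl(p_i^{(\alpha)}\cdot\zeta\bigr)=0\qquad\text{for all }i\le j_\alpha\text{ and all }\zeta\in H^*(\mathcal J).\tag{6}$$

**(4.2) Proposition.** *If a cycle $Z$ on $\mathcal J$ is algebraically trivial on the geometric generic fibre, then $\lambda([Z])=0$.*

*Proof.* We may assume that $Z$ has codimension $c=\sum(j_\alpha+1)$. Spreading out an algebraic equivalence and shrinking, we find:

- a dense open $U\subset B$ and a connected finite étale cover $\widetilde U\to U$;
- a connected affine $T$, étale over $\widetilde U\times\mathbb A^1$, with two sections $\sigma_0,\sigma_1\colon\widetilde U\to T$;
- a cycle $\widetilde Z$ on $\mathcal J_T$ with $Z=\sigma_1^*\widetilde Z-\sigma_0^*\widetilde Z$ over $\widetilde U$.

Let $z$ and $\tilde z$ be the components of $[Z]$ and $[\widetilde Z]$ that have weight $j_\alpha+2$ in the factor $\alpha$, for every $\alpha$. They are algebraic classes, and $\lambda([Z])=\lambda(z)$.

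*Step 1: the shape of $\tilde z$.* Take $|N_\alpha|=j_\alpha+2$. Let $\varphi\colon\mathcal C^N_T\to\mathcal J_T$ be the sum of the Abel–Jacobi maps. Define
$$\Pi\colon H^*(\mathcal C_T^N)\to H^*(\mathcal J_T),\qquad\Pi(\eta)=\mathrm{pr}_*\Bigl(\eta\cdot\prod_{a\in N}\ell_a\Bigr),$$
where $\ell_a$ is the Poincaré class of the coordinate $a$.

The image of $\Pi$ has weights $(j_\alpha+2)_\alpha$. On that summand $\Pi\varphi^*$ is induced by an endomorphism of the local system $\boxtimes_\alpha\wedge^{j_\alpha+2}\mathbb V_\alpha$. On a fibre this endomorphism is $\pm\prod(j_\alpha+2)!$. So $\Pi\varphi^*\tilde z$ is a non-zero multiple of $\tilde z$.

Since $|N|=c+s$, Proposition 3.7 applies to $\varphi^*\tilde z\in F^c\mathsf H^{2c}$ with $r=s$. The map $\Pi$ kills the terms of kind (a), because $\ell_a$ vanishes on $z_a=o$. In a term of kind (b), it turns a block $I\subset N_\alpha$ into a factor $|I|!\,p^{(\alpha)}_{|I|-1}$.

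There are $s$ disjoint blocks. So either one of them is a proper subset of some $N_\alpha$, or they are $N_1,\dots,N_s$. In the second case $\zeta\in\mathsf H^0(T)$ is a constant. Hence in $\mathsf H^*(\mathcal J_T)$ we have
$$\tilde z=\kappa\prod_\alpha p^{(\alpha)}_{j_\alpha+1}+\sum_\alpha\sum_{i\le j_\alpha}p_i^{(\alpha)}\tilde\zeta_{\alpha,i},\qquad\kappa\in\mathbb C.$$

*Step 2: descent.* Apply $\sigma_1^*-\sigma_0^*$, which kills the first term. Take the normalized trace to $U$, and extend the coefficients to pure classes $\zeta_{\alpha,i}$ on $\mathcal J$. We obtain a pure class
$$\eta=z-\sum_\alpha\sum_{i\le j_\alpha}p_i^{(\alpha)}\zeta_{\alpha,i}\in H^{2c}(\mathcal J)$$
that vanishes over $U\cap B'$. By (6), $\lambda(z)=\lambda(\eta)$.

By 0.3 and Lemma 3.2, the image of $\eta$ in $\mathsf H^*(\mathcal J_B)$ is a sum of Gysin images of pure classes from resolutions of the part over $B\setminus U$. Subtract these from $\eta|_B$ and extend the difference to $\mathcal J$. This gives a class $\nu$ that vanishes over $B'$ and agrees with $\eta$ over $U$. By Proposition 2.5(iii), $\lambda(\eta)=\lambda(\nu)$.

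Finally, $\lambda(\nu)=\lambda(\nu_0)$, where $\nu_0$ is the component of $\nu$ in $\bigotimes_\alpha H^{j_\alpha}(\mathcal M_\alpha,\wedge^{j_\alpha+2}\mathbb V_\alpha)$. By the Lefschetz theorem for general linear sections of a smooth quasi-projective variety ([10], Part II, 1.2), the pair $(B_\alpha,B'_\alpha)$ is $j_\alpha$-connected. So restriction to $B'_\alpha$ is injective on $H^{j_\alpha}$ with local coefficients. As $\nu_0$ vanishes over $B'$, it vanishes over $B$. Proposition 2.5(iii) now gives $\lambda(\nu_0)=0$. $\square$

**(4.3) Proof of Theorem A.** Let $P\in R_{(j)}$ map to zero in $A(J)$ for the geometric generic curve of genus $g$. By Corollary 1.5 it suffices to show that $P$ is killed by every product
$$G_{j_1}\cdots G_{j_s}\cdot E_1^e\qquad\text{with}\qquad g=\sum(2j_\alpha+2)+e.$$

Let $(C_1,\dots,C_s)$ be the geometric generic point of $B$. Join these curves and $e$ copies of $X$ at their marked points, using rational components, to form a curve of compact type and genus $g$. Its Jacobian is $\prod J(C_\alpha)\times X^e$, and its class $p_i$ is the sum of the classes $p_i$ of the factors. Algebraic triviality is preserved by specialization in a smooth proper family ([9], §20.3). So the iterated coproduct of $P$ lies in
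$$\mathcal K:=\mathrm{Ker}\Bigl(R^{\otimes(s+e)}\longrightarrow A\bigl(\textstyle\prod J(C_\alpha)\times X^e\bigr)\Bigr).$$

Restrict to the origin of $X^e$ and apply Propositions 4.2 and 2.5(i). This shows that the functional
$$t_{j_1+1}\otimes\dots\otimes t_{j_s+1}\otimes1\otimes\dots\otimes1$$
annihilates $\mathcal K$.

The copy of $\mathfrak{sl}_2$ belonging to each factor acts by correspondences, so each of these copies preserves $\mathcal K$. The annihilator of $\mathcal K$ therefore contains the module that our functional generates under $(\mathfrak{sl}_2)^{s+e}$. That module is $G_{j_1}\otimes\dots\otimes G_{j_s}\otimes E_1^{\otimes e}$.

Thus $P$ is killed by all the products above, hence by all of $\mathcal R_{(j)}^\vee$. So $P=0$ in $\mathcal R$. The decomposition of $\mathcal T(C)_{(j)}$ now follows from Corollary 1.5. $\square$
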